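# The average number of points on elliptic curves: beyond the Walfisz exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K^*$ be the David–Smith function, which governs how often an elliptic curve has $N$ points modulo a prime. We prove
$$\sum_{N\le x}K^*(N)=x-\tfrac12\log x+O\big((\log x)^{3/5}(\log\log x)^4\big).$$
The best previous result was $x+O(\log x)$. The proof rests on a new bound for very short trilinear exponential sums, obtained by an entropy argument. The same bound lowers the exponent $2/3$ to $3/5$ in Walfisz's estimates for $\sum\sigma(n)$ and $\sum\varphi(n)$.

## 1. Introduction

For $N\ge1$ put
$$K^*(N)=\frac N{\varphi(N)}\prod_{p\nmid N}\Bigg(1-\frac{\big(\frac{N-1}p\big)^2p+1}{(p-1)^2(p+1)}\Bigg)\prod_{p^\nu\|N}\Big(1-\frac1{p^\nu(p-1)}\Big).$$
David and Smith [DS] introduced this function. Under a conjecture on primes in short intervals, $K^*(N)/\log N$ is asymptotic to the average, over elliptic curves $E/\mathbb Q$, of the number of primes $p$ with $\#E(\mathbb F_p)=N$.

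### Previous results

The main theorem of Martin, Pollack and Smith [MPS] states that
$$\sum_{N\le x}K^*(N)=x+O\Big(\frac x{\log x}\Big),\qquad \sum_{\substack{N\le x\\N\text{ odd}}}K^*(N)=\frac x3+O\Big(\frac x{\log x}\Big).$$
Balasubramanian and Giri [BG, Theorem 2] reduced both error terms to $O(\log x)$. To my knowledge this is the best known result.

Let $\psi(t)=t-\lfloor t\rfloor-\frac12$. Further progress depends on sums like $\sum_{n\le x}n^{-1}\psi(x/n)$, which also control two classical error terms.

- For $\sum_{n\le x}\sigma(n)$, Walfisz [W] obtained the error $O(x(\log x)^{2/3})$ in 1963. This is recorded as still the best known in [BD] (July 2026).
- For $\sum_{n\le x}\varphi(n)$, Liu [L] refined Walfisz's work to obtain the error $O(x(\log x)^{2/3}(\log\log x)^{1/3})$. Suzuki [S] generalised this.

The exponent $2/3$ comes from Vinogradov's method.

### New results

All results are unconditional, and all implied constants are absolute. For $x\ge16$ write
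$$\mathcal E(x)=(\log x)^{3/5}(\log\log x)^4 .$$

**Theorem 1.** *We have*
$$\sum_{N\le x}K^*(N)=x-\frac12\log x+O(\mathcal E(x)),\qquad \sum_{\substack{N\le x\\N\text{ odd}}}K^*(N)=\frac x3+O(\mathcal E(x)).$$

Neither error term can be $o(\log\log x)$, because $K^*(N)\gg N/\varphi(N)$.

**Theorem 2.** *We have*
$$\sum_{n\le x}\sigma(n)=\frac{\pi^2}{12}x^2+O(x\,\mathcal E(x)),\qquad \sum_{n\le x}\varphi(n)=\frac3{\pi^2}x^2+O(x\,\mathcal E(x)).$$

Write $e(t)=e^{2\pi it}$, and let $p\sim P$ mean that $p$ is a prime in $(P,2P]$. Both theorems follow from the next estimate.

**Theorem 3.** *Let $y$ be sufficiently large and $L=\log y$. Suppose that*
$$P_1,P_2,P_3\ge\exp\big(L^{3/5}(\log L)^2\big),\qquad P_1P_2P_3\le y\exp(-L^{1/2}).$$
*Then, for any complex coefficients of modulus at most $1$,*
$$\sum_{p_1\sim P_1}\sum_{p_2\sim P_2}\sum_{p_3\sim P_3}\alpha_{p_1}\beta_{p_2}\gamma_{p_3}\,e\Big(\frac y{p_1p_2p_3}\Big)\ll P_1P_2P_3\exp\big(-(\log L)^2\big).$$

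Theorem 3 in turn uses a result on sums of dilates. Write $\lambda\cdot A=\{\lambda a:a\in A\}$.

**Theorem 4.** *Let $L$ be sufficiently large, let $\ell\le L$ be a power of $2$, let $r\ge1$, and put $\kappa=10^4r(\log L)^2$. Let $A\subset\mathbb Z$ satisfy $\kappa\le\log|A|\le L$ and*
$$|A\pm2^j\cdot A|\le e^r|A|\qquad(0\le j\le\ell)$$
*for both signs. Put $w=\lfloor\kappa^{-1}\log|A|\rfloor$. Then there is an arithmetic progression $P$ of $2^{\ell w}$ integers, with nonzero common difference in $A-A$, such that $|A\cap P|\ge e^{-\kappa}|P|$.*

### Method and credit

Suppose the sum in Theorem 3 is large. Karatsuba's method for short Kloosterman sums ([K]; see also [BGa]) produces about $y^{1/2}$ integers $\xi\in[-y,y]$ at which $\sum_{p\sim P_2}e(\xi/p)$ is large. The large sieve allows about $y^{1/2}$ such integers, so there is no immediate contradiction.

However, this near equality forces many of them to form a set with small sums of dilates. By Theorem 4 that set is dense in a long progression, and this does contradict the large sieve.

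The use of additive structure in a large spectrum follows Bourgain, Glibichuk and Konyagin [BGK]. The calculus of dilates is as in Bourgain, Katz and Tao [BKT]. Steps 1 and 2 in the proof of Theorem 4 adapt to dilates the entropy minimisation and almost-period arguments of Raghavan [Ra], which build on the fibring inequality of Gowers, Green, Manners and Tao [GGMT]. We prove the versions we need in full.

## 2. Standard tools

**(T1) Vinogradov's bound** ([W]; in this form [S, Lemma 3]). There is $c>0$ such that, for $P,Y\ge4$,
$$\sum_{P<n\le2P}e(Y/n)\ll P\exp\Big(-c\frac{(\log P)^3}{(\log Y)^2}\Big)+\frac{P^2}Y .$$

**(T2) The large sieve** [MV]. If the points $\theta$ are $\delta$-spaced modulo $1$, then
$$\sum_{u=1}^J\Big|\sum_\theta c_\theta e(u\theta)\Big|^2\le(J+\delta^{-1})\sum_\theta|c_\theta|^2 .$$

**(T3) Vaaler's approximation** [V]. For each integer $H\ge1$ there are coefficients $|c_h|\le1/|h|$ such that, for all real $t$,
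$$\Big|\psi(t)-\sum_{1\le|h|\le H}c_he(ht)\Big|\le\frac1{2H+2}\sum_{|h|\le H}\Big(1-\frac{|h|}{H+1}\Big)e(ht).$$

**(T4) Ruzsa's inequalities** ([Ru], [TV]). For finite nonempty subsets of an abelian group:

- (a) $|A-C|\,|B|\le|A-B|\,|B-C|$.
- (b) $A$ is covered by at most $|A+B|/|B|$ translates of $B-B$.
- (c) If $|A+B_i|\le K_i|A|$ for $1\le i\le h$, then $|B_1+\dots+B_h|\le K_1\cdots K_h|A|$.

**(T5) The Balog–Szemerédi–Gowers theorem** ([TV, Theorem 2.29], combined with (T4a)). Let $\Omega$ be a finite subset of an abelian group, and let $K_1\ge1$. Suppose that at least $\delta|\Omega|^2$ pairs $(a,b)\in\Omega^2$ have $a-b$ in a given set of size at most $K_1|\Omega|$. Then some $\Omega'\subset\Omega$ satisfies
$$|\Omega'|\gg\delta|\Omega|,\qquad|\Omega'-\Omega'|\le(2K_1/\delta)^{O(1)}|\Omega|.$$
It will matter that the lower bound for $|\Omega'|$ does not involve $K_1$.

**(T6) Entropy.** All random variables take finitely many values, and $\mathbb H$ denotes Shannon entropy with natural logarithms. For independent integer-valued $X,Y,Z$, the difference $\mathbb H(X+Z)-\mathbb H(X)$ is the mutual information of $Z$ and $X+Z$. Nonnegativity and data processing therefore give
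$$\mathbb H(X+Z)\ge\mathbb H(X),\tag{1}$$
$$\mathbb H(X+Y+Z)-\mathbb H(X+Y)\le\mathbb H(X+Z)-\mathbb H(X).\tag{2}$$
We also use Pinsker's inequality $d_{\rm TV}\le(D_{\rm KL}/2)^{1/2}$.

## 3. Proof of Theorem 4

A *conditioned variable* is a pair $\mathbf X=(X\mid W)$ of jointly distributed random variables with $X$ integer-valued. Its entropy is $\mathbb H(\mathbf X)=\mathbb H(X\mid W)$. It is *$A$-valued* if $X$ is.

Linear combinations are always formed from independent copies of the pairs, keeping all the conditioning:
$$\mathbf X_1+\lambda\mathbf X_2=(X_1+\lambda X_2\mid W_1,W_2).$$
We write $\mathbf X'$ for an independent copy of $\mathbf X$. By averaging, (1) holds for conditioned variables.

Let $T$ be the power of $2$ in $[L^{10},2L^{10})$, and let $m=\log_2(\ell T)\le17\log L$. Let the list $\mu_1,\dots,\mu_m$ consist of the numbers $2^{2^i}$ for $0\le i<\log_2\ell$, together with $\log_2T$ copies of $1$. Its $2^m$ subset products are the numbers $2^j$ with $0\le j<\ell$, each occurring $T$ times. Put $\kappa_0=m^2r+1$, so that
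$$30\kappa_0\le\kappa\le\log|A|\le L .$$

### Step 1. A variable whose sums of dilates grow slowly

Define
$$\Phi(\mathbf X)=\sum_{i=1}^m\big(\mathbb H(\mathbf X+\mu_i\mathbf X')-\mathbb H(\mathbf X)\big),\qquad\tau(\mathbf X)=m\Phi(\mathbf X)-\mathbb H(\mathbf X).$$
Each term of $\Phi$ is nonnegative. Both functionals are invariant under nonzero dilation.

Let $\mathbf S=(S\mid W_1)$ and $\mathbf Y=(Y\mid W_2)$ be independent, let $\lambda$ be a nonzero integer, and put $\mathbf F=(Y\mid S+\lambda Y,W_1,W_2)$. The chain rule gives
$$\mathbb H(\mathbf S+\lambda\mathbf Y)+\mathbb H(\mathbf F)=\mathbb H(\mathbf S)+\mathbb H(\mathbf Y).$$
Apply the same identity to $\mathbf S+\mu_i\mathbf S'$ and $\mathbf Y+\mu_i\mathbf Y'$. Conditioning on both $S+\lambda Y$ and $S'+\lambda Y'$ is finer than conditioning on a linear combination of them. Hence
$$\mathbb H\big((\mathbf S+\lambda\mathbf Y)+\mu_i(\mathbf S+\lambda\mathbf Y)'\big)+\mathbb H(\mathbf F+\mu_i\mathbf F')\le\mathbb H(\mathbf S+\mu_i\mathbf S')+\mathbb H(\mathbf Y+\mu_i\mathbf Y').$$
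These two displays imply
$$\tau(\mathbf S+\lambda\mathbf Y)+\tau(\mathbf F)\le\tau(\mathbf S)+\tau(\mathbf Y).\tag{3}$$

Let $\tau_0$ be the infimum of $\tau$ over all $A$-valued conditioned variables. Clearly $\tau_0\ge-\log|A|$. The uniform distribution on $A$ shows that $\tau_0\le m^2r-\log|A|$.

Fix an $A$-valued $\mathbf Y$ with $\tau(\mathbf Y)\le\tau_0+2^{-m}$. Then $\mathbf F$ is also $A$-valued, so (3) gives
$$\tau(\mathbf S+\lambda\mathbf Y)\le\tau(\mathbf S)+2^{-m}.$$
By induction, $\tau(\mathbf S)\le\tau_0+1$ whenever $\mathbf S$ is a combination of between $1$ and $2^m$ copies of $\mathbf Y$ with nonzero integer coefficients. For all such $\mathbf S$ we therefore have
$$0\le m\Phi(\mathbf S)\le h(\mathbf S),\qquad\text{where }h(\mathbf S):=\mathbb H(\mathbf S)-\log|A|+\kappa_0 .\tag{4}$$
In particular $0\le h(\mathbf Y)\le\kappa_0$.

Put $\mathbf S_0=\mathbf Y$ and $\mathbf S_i=\mathbf S_{i-1}+\mu_i\mathbf S_{i-1}'$. By (4),
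$$h(\mathbf S_i)\le h(\mathbf S_{i-1})+\Phi(\mathbf S_{i-1})\le(1+1/m)\,h(\mathbf S_{i-1}).$$
So $h(\mathbf S_m)\le3h(\mathbf Y)$, and we conclude that
$$\log|A|-\mathbb H(\mathbf Y)\le\kappa_0,\qquad\mathbb H(\mathbf S_m)-\mathbb H(\mathbf Y)\le2\kappa_0 .\tag{5}$$

### Step 2. Almost periods

The variable $\mathbf S_m$ is a sum of $T$ copies of $\mathbf Z=\sum_{0\le j<\ell}2^j\mathbf Y_j$, where the $\mathbf Y_j$ are copies of $\mathbf Y$. By (5) and telescoping, there is $1\le t<T$ such that the sum $\mathbf V$ of $t$ copies of $\mathbf Z$ satisfies
$$\mathbb H(\mathbf V+\mathbf Z)-\mathbb H(\mathbf V)\le4\kappa_0/T .$$
By (1) and (5), it follows that
$$\sum_{j<\ell}\big(\mathbb H(\mathbf V+2^j\mathbf Y)-\mathbb H(\mathbf V)\big)\le4L^{-8},\qquad\mathbb H(\mathbf V)-\mathbb H(\mathbf Y)\le2\kappa_0 .$$

Now fix values of all conditioning variables in $\mathbf V$ and in one further copy of $\mathbf Y$. This gives ordinary independent variables $V$ and $Y$, with $Y\in A$. Moreover $V$ is a sum of independent terms, one of which is an $A$-valued variable $Y_0$ with coefficient $1$.

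The three left sides in (6) below are nonnegative for every choice of values. By Markov's inequality, some choice makes each at most four times its mean:
$$\sum_{j<\ell}\big(\mathbb H(V+2^jY)-\mathbb H(V)\big)\le16L^{-8},\qquad\log|A|-\mathbb H(Y)\le4\kappa_0,\qquad\mathbb H(V)-\mathbb H(Y_0)\le8\kappa_0 .\tag{6}$$

The first quantity equals
$$\sum_b\mathbb P(Y=b)\sum_{j<\ell}D_{\rm KL}\big(V+2^jb\,\big\|\,V+2^jY\big).$$
Let $B\subset A$ be the set of $b$ in the support of $Y$ for which the inner sum is at most $32L^{-8}$. Then $\mathbb P(Y\in B)\ge\frac12$. Hence $\mathbb H(Y)\le\log2+\frac12\log|B|+\frac12\log|A|$, and (6) gives
$$|B|\ge e^{-10\kappa_0}|A|\ge|A|^{2/3}.\tag{7}$$

For $z\in\mathbb Z$ put $\|z\|=d_{\rm TV}(V+z,V)$. This function is even and subadditive. Let $D=B-B$. Pinsker's inequality and the triangle inequality give
$$\|2^jz\|\le8L^{-4}\qquad(z\in D,\ 0\le j<\ell).\tag{8}$$

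### Step 3. An almost period that survives many doublings

By (T4c),
$$|B+2^\ell\cdot D|\le|A+2^\ell\cdot A-2^\ell\cdot A|\le e^{3r}|A|.$$
By (T4b) and (7), we have $2^\ell\cdot D\subset C+D$ for some set $C$ with $|C|\le e^{13\kappa_0}$. Choose maps $c:D\to C$ and $g:D\to D$ with $2^\ell z=c(z)+g(z)$.

Fix $b_0\in B$. To each $z\in B-b_0$ attach the sequence $\big(c(g^i(z))\big)_{0\le i<w}$, where $g^i$ is the $i$-th iterate of $g$. The number of possible sequences is at most $|C|^w\le|A|^{13/30}<|B|$. So two distinct elements $z,z'$ have the same sequence.

Put $\xi=z-z'$, a nonzero element of $A-A$. Induction on $i$ gives
$$2^{\ell i}\xi=g^i(z)-g^i(z')\in D-D\qquad(0\le i<w).$$
By (8),
$$\|2^j\xi\|\le16L^{-4}\qquad(0\le j<\ell w).\tag{9}$$

### Step 4. The progression

Let $\varepsilon$ be uniform on $\{0,1\}$ and independent of $V$. We claim that
$$\mathbb H(V+\varepsilon z)-\mathbb H(V)\le\|z\|.\tag{10}$$
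Indeed, with $\delta=\|z\|$, the laws of $V$ and $V+z$ can be written as $(1-\delta)\nu+\delta\nu_0$ and $(1-\delta)\nu+\delta\nu_1$ for probability measures $\nu,\nu_0,\nu_1$. Mutual information is convex in the channel. So the mutual information of $\varepsilon$ and $V+\varepsilon z$ is at most $\delta\log2$, which proves (10).

Let $U=\sum_{j<\ell w}\varepsilon_j2^j\xi$, where the $\varepsilon_j$ are new independent copies of $\varepsilon$. Then $U$ is uniform on $P_0=\{u\xi:0\le u<2^{\ell w}\}$. Since $\ell w\le L^2$, the bounds (2), (9) and (10) give $\mathbb H(V+U)\le\mathbb H(V)+1$. By (1) and (6),
$$\mathbb H(Y_0+U)\le\mathbb H(V+U)\le\mathbb H(Y_0)+\kappa .$$
Therefore
$$\mathbb H(U\mid Y_0+U)=\mathbb H(U)+\mathbb H(Y_0)-\mathbb H(Y_0+U)\ge\log|P_0|-\kappa .$$
So for some value $a$ of $Y_0+U$, at least $e^{-\kappa}|P_0|$ elements $u\in P_0$ satisfy $a-u\in A$. Take $P=a-P_0$. ∎

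## 4. Proof of Theorem 3

### 4.1. The case of one long variable

Suppose some $P_i$ exceeds $\exp(L^{3/4})$. By symmetry we may take $i=1$. Fix $p_3$, and let $\Sigma$ be the sum over $p_1,p_2$. By Cauchy–Schwarz,
$$|\Sigma|^2\ll P_1\sum_{p,p'\sim P_2}\Big|\sum_{P_1<n\le2P_1}e(Y/n)\Big|,\qquad Y=\frac{y\,|p-p'|}{pp'p_3}.$$
Put $R=\exp(L^{1/2}/2)$. There are $O(P_2^2/R)$ pairs with $|p-p'|\le P_2/R$, and we bound their inner sums trivially. For the other pairs $P_1R/8\le Y\le y$, so (T1) bounds the inner sum by $O(P_1\exp(-cL^{1/4}))$. Thus $\Sigma\ll P_1P_2\exp(-cL^{1/4}/2)$, which suffices.

### 4.2. Set-up for the remaining case

Rename $P_1,P_2,P_3$ as $M,N,Q$, and let $\mathcal M,\mathcal N,\mathcal Q$ be the corresponding sets of primes. We may now assume
$$L^{3/5}(\log L)^2\le\log M,\ \log N,\ \log Q\le L^{3/4}.$$
Chebyshev's estimates give $|\mathcal M|\ge2M/L$, and likewise for $\mathcal N$ and $\mathcal Q$. Put
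$$\rho=\exp(-L^{2/5}),\qquad K=\exp\big(L^{4/5}(\log L)^{-2}\big).$$
Write $F_1\lesssim F_2$ for $F_1\le K^{O(1)}F_2$. Each of $M,N,Q$ is at most $K$, and exceeds any fixed power of $1/\rho$ when $y$ is large.

Let $\mathbb E$ denote an average, and define
$$G(\xi)=\mathbb E_{n\in\mathcal N}\,e(\xi/n),\qquad\Lambda=\{\xi\in\mathbb Z:|G(\xi)|\ge\rho^3\}.$$

**Lemma 5.** *Let $P=\{\xi_0+ud:1\le u\le J\}$ be a progression of integers with $J\le y^2$ and $0<|d|\le y^2$. Then $|\Lambda\cap P|\lesssim J^{1/2}$.*

*Proof.* At most $3L$ primes divide $d$. Delete their terms from $G$, keeping the normalisation, and call the result $G_1$. Then $|G_1|\ge\rho^3/2$ on $\Lambda$.

Let $t$ be the least positive integer with $(2N)^{2t}\ge J$. Then $(2N)^t\le2NJ^{1/2}$ and $t\ll L^{2/5}(\log L)^{-2}$. Expand
$$G_1(\xi_0+ud)^t=\sum_\theta c_\theta e(u\theta).$$
There is one frequency $\theta=d\sum_i1/n_i$ for each multiset $\{n_1,\dots,n_t\}$ of remaining primes.

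If the multiplicities of a prime $n$ in two multisets differ, they differ by at most $t<n$. Since $n\nmid d$, the prime $n$ then divides the denominator of the difference of the two frequencies. So the frequencies are distinct modulo $1$, and hence $(2N)^{-2t}$-spaced.

Also $\sum|c_\theta|\le1$ and $\max|c_\theta|\le t!\,|\mathcal N|^{-t}\le(L^2/(2N))^t$. By (T2),
$$|\Lambda\cap P|\,(\rho^3/2)^{2t}\le2(2N)^tL^{2t}\le4NL^{2t}J^{1/2}.$$
The lemma follows because $4N(2L/\rho^3)^{2t}\lesssim1$. ∎

Suppose, for a contradiction, that
$$\big|\mathbb E_{m\in\mathcal M,\,n\in\mathcal N,\,q\in\mathcal Q}\ \alpha_m\beta_n\gamma_q\,e\big(y/(mnq)\big)\big|\ge\exp\big(-(\log L)^2\big).\tag{11}$$

### 4.3. Many large values of $G$

Let $s$ be the largest even integer with $(2M)^{2s}\le y/(2Q)$. Then $2\le s\le\frac12L^{2/5}(\log L)^{-2}$. Define
$$\mathcal U=\Big\{y\sum_{i=1}^s\frac{(-1)^i}{m_i}:\ m_1,\dots,m_s\in\mathcal M\text{ distinct}\Big\}\subset[-y,y].$$
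By considering denominators, we see that each element of $\mathcal U$ arises from exactly $((s/2)!)^2$ tuples. Distinct elements differ by at least $y(2M)^{-2s}\ge2Q$. Since $(2M/L^2)^s\le\binom{|\mathcal M|}s\le|\mathcal U|\le(2M)^s$, we have
$$y^{1/2}\lesssim|\mathcal U|\le y^{1/2}.$$

Apply Hölder's inequality to (11) and expand the $s$-th power:
$$\rho^{1/2}\le\mathbb E_{n,q}\Big|\mathbb E_m\alpha_me\Big(\frac y{mnq}\Big)\Big|^s\le\mathbb E_{m_1,\dots,m_s,q}\Big|G\Big(\frac yq\sum_{i=1}^s\frac{(-1)^i}{m_i}\Big)\Big|.$$
The proportion of tuples with a repeated prime is at most $s^2/|\mathcal M|$. Also $|G'|\le2\pi/N$. So, with $\xi(u,q)=\lfloor u/q\rfloor$,
$$\mathbb E_{u\in\mathcal U,\,q\in\mathcal Q}\,|G(\xi(u,q))|\ge2\rho .$$
For fixed $q$, the map $u\mapsto\xi(u,q)$ is injective, by the spacing of $\mathcal U$. Hence the set
$$\Omega=\{(\xi(u,q),q):u\in\mathcal U,\ q\in\mathcal Q,\ |G(\xi(u,q))|\ge\rho\}\subset\mathbb Z^2$$
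satisfies $\rho|\mathcal U||\mathcal Q|\le|\Omega|\le|\mathcal U||\mathcal Q|$.

### 4.4. A subset with a small difference set

Choose $c_\xi$ of modulus $1$ with $c_\xi G(\xi)=|G(\xi)|$. By Cauchy–Schwarz,
$$\rho^2\le\mathbb E_n\big|\mathbb E_{(\xi,q)\in\Omega}\,c_\xi e(\xi/n)\big|^2\le\mathbb E_{(\xi,q),(\xi',q')\in\Omega}\,|G(\xi-\xi')|.$$
So at least $\rho^3|\Omega|^2$ pairs have $\xi-\xi'\in\Lambda$. The differences of these pairs lie in
$$(\Lambda\cap[-2y,2y])\times(\mathbb Z\cap[-Q,Q]).$$
By Lemma 5, this set has size $\lesssim y^{1/2}\lesssim|\Omega|$. Now (T5) gives $\Omega'\subset\Omega$ with
$$|\Omega'|\gg\rho^4|\mathcal U||\mathcal Q|,\qquad|\Omega'-\Omega'|\lesssim y^{1/2}.$$
Let $A$ be the projection of $\Omega'$ to the first coordinate. Then
$$A\subset\Lambda\cap[-y,y],\qquad y^{1/2}\lesssim|A|\le|A-A|\lesssim y^{1/2}.\tag{12}$$

### 4.5. Sums of dilates of $A$ are small

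For nonzero rational $\lambda$ put $\Delta(\lambda)=\log(|A-\lambda\cdot A|/|A|)$. Clearly $\Delta(1/\lambda)=\Delta(\lambda)$. From (T4a), and from (T4c) with base set $-A$, we get
$$\Delta(\lambda\lambda')\le\Delta(\lambda)+\Delta(\lambda'),\qquad\Delta(-1)\le2\Delta(1),\qquad\Delta(\lambda+\lambda')\le\Delta(-1)+\Delta(\lambda)+\Delta(\lambda'),\tag{13}$$
the last when $\lambda+\lambda'\ne0$. By (12), $\Delta(1)\ll\log K$.

Let $\mathcal U_q=\{u\in\mathcal U:(\xi(u,q),q)\in\Omega'\}$. Then $\mathbb E_q|\mathcal U_q|\gg\rho^4|\mathcal U|$. By Cauchy–Schwarz,
$$\mathbb E_{q,q_0}|\mathcal U_q\cap\mathcal U_{q_0}|\gg\rho^8|\mathcal U|.$$
So there are $q_0\in\mathcal Q$ and $\mathcal Q'\subset\mathcal Q$ with
$$|\mathcal Q'|\ge\rho^9|\mathcal Q|\ge Q^{9/10},\qquad|\mathcal U_q\cap\mathcal U_{q_0}|\ge\rho^9|\mathcal U|\quad(q\in\mathcal Q').$$

Fix $q\in\mathcal Q'$. For $u\in\mathcal U_q\cap\mathcal U_{q_0}$, the integer $q\,\xi(u,q)-q_0\,\xi(u,q_0)$ lies in $[-2Q,2Q]$. Let $z$ be its most frequent value. Then the set $I=(q\cdot A)\cap(q_0\cdot A+z)$ has $|I|\gtrsim y^{1/2}$. By (T4a),
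$$|q\cdot A-q_0\cdot A|\le\frac{|q\cdot A-I|\,|I-q_0\cdot A|}{|I|}\le\frac{|A-A|^2}{|I|}\lesssim|A|.$$
Thus $\Delta(q/q_0)\ll\log K$ for every $q\in\mathcal Q'$.

Let $\lambda\le Q^{1/2}$ be a positive integer. For $q_1,q_2\in\mathcal Q'$, the number $q_1+\lambda q_2$ takes at most $4Q^{3/2}<|\mathcal Q'|^2$ values. So $q_1+\lambda q_2=q_3+\lambda q_4$ for two distinct pairs, and
$$\lambda=\frac{q_1/q_0-q_3/q_0}{q_4/q_0-q_2/q_0}$$
with nonzero numerator and denominator. A bounded number of applications of (13) now gives
$$|A\pm\lambda\cdot A|\le K^{C_0}|A|\qquad(1\le\lambda\le Q^{1/2}),\tag{14}$$
where $C_0\ge1$ is absolute.

### 4.6. The contradiction

Let $\ell$ be the largest power of $2$ with $2^\ell\le Q^{1/2}$. Then $L^{3/5}(\log L)^2\ll\ell\le L^{3/4}$. By (12), $\log|A|=(\frac12+o(1))L$.

By (14), Theorem 4 applies with $r=C_0\log K$. Here $\kappa\asymp L^{4/5}$ and $w\asymp L^{1/5}$. We obtain a progression $P$ of length $J=2^{\ell w}$, with nonzero common difference of modulus at most $2y$, such that
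$$|A\cap P|\ge e^{-\kappa}J,\qquad L^{4/5}(\log L)^2\ll\log J\ll L^{19/20}.$$
Since $A\subset\Lambda$, Lemma 5 gives $e^{-\kappa}J\lesssim J^{1/2}$. Hence $\log J\ll L^{4/5}$, which is a contradiction for large $y$. So (11) is false, and Theorem 3 follows. ∎

## 5. Sums of fractional parts

**Proposition 6.** *Let $x\ge16$, and let $d\le(\log x)^3$ be a positive integer. Let $\chi$ be multiplicative with $|\chi|\le1$. Let $a:\mathbb Z\to\mathbb C$ and $\theta:\mathbb Z\to\mathbb R/\mathbb Z$ have period $d$, with $|a|\le1$. Then*
$$\sum_{n\le x}\frac{\chi(n)a(n)}n\,\psi\Big(\frac xn+\theta(n)\Big)\ll\mathcal E(x).$$

*Proof.* We may assume that $x$ is large. Put $L=\log x$, and let $z$ be the least power of $2$ with $\log z\ge(2L)^{3/5}(\log2L)^2$.

Call the intervals $(P,2P]$ with $P=z,2z,4z,\dots$ *blocks*. Counting prime factors with multiplicity, call $n$ *regular* if it has at least three prime factors above $z$ and at most one in each block. By Mertens' and Chebyshev's estimates, the sum of $1/n$ over irregular $n\le x$ is
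$$\ll\prod_{p\le z}\Big(1-\frac1p\Big)^{-1}\Big(1+\sum_{p\le x}\frac1p\Big)^2+L\sum_{P=z,2z,\dots}\Big(\sum_{p\sim P}\frac1p\Big)^2\ll(\log z)(\log L)^2+\frac L{\log z}\ll\mathcal E(x).$$

Singling out the three largest prime factors partitions the regular integers into boxes
$$\mathcal B=\{kp_1p_2p_3:\ p_1\sim P_1,\ p_2\sim P_2,\ p_3\sim P_3\}.$$
Here $z\le P_1<P_2<P_3$ are powers of $2$. The integer $k$ has no prime factor above $P_1$ and at most one in each block.

Boxes with $kP_1P_2P_3>x/z$ contain only integers $n>x/z$, so together they contribute $O(\log z)$. Every other box lies entirely in $[1,x]$. Fix one of these.

Let $1\le|h|\le L$ and $y=|h|x/k$. Then $zP_1P_2P_3\le y\le x^2$, so the hypotheses of Theorem 3 hold. Let $\chi_1$ be multiplicative and $a_1$ be $d$-periodic, both bounded by $1$. Split each $p_i$ into residue classes modulo $d$, so that $a_1(n)$ is constant on each of the $d^3$ pieces. Apply Theorem 3 with the coefficients $\chi_1(p_i)P_i/p_i$ restricted to these classes, conjugating if $h<0$. This gives
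$$\sum_{n\in\mathcal B}\frac{\chi_1(n)a_1(n)}n\,e\Big(\frac{hx}n\Big)\ll\frac{d^3}k\exp\big(-(\log\log z)^2\big)\ll\frac1{kL^5}.\tag{15}$$

Now use (T3) with $H=\lfloor L\rfloor$. For the approximating polynomial, apply (15) with $\chi_1=\chi$ and $a_1(n)=a(n)e(h\theta(n))$. For the terms $h\ne0$ of the majorant, apply it with $\chi_1=1$ and $a_1(n)=e(h\theta(n))$. The contribution of $\mathcal B$ is therefore
$$\ll\frac1L\sum_{n\in\mathcal B}\frac1n+\frac1{kL^4}\ll\frac1L\sum_{n\in\mathcal B}\frac1n,$$
because $\sum_{n\in\mathcal B}1/n\gg1/(kL^3)$. These boxes are disjoint subsets of $[1,x]$, so their total contribution is $O(1)$. ∎

**Proof of Theorem 2.** We have $\sigma=\chi*\mathrm{id}$ with $\chi=1$, and $\varphi=\chi*\mathrm{id}$ with $\chi=\mu$. Since $\lfloor t\rfloor(\lfloor t\rfloor+1)=(t-\psi(t))^2-\frac14$,
$$\sum_{n\le x}(\chi*\mathrm{id})(n)=\frac{x^2}2\sum_{n=1}^\infty\frac{\chi(n)}{n^2}-x\sum_{n\le x}\frac{\chi(n)}n\psi\Big(\frac xn\Big)+O(x).$$
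Apply Proposition 6 with $d=1$. ∎

## 6. Proof of Theorem 1

### The convolution identity

We use the factorisation from [MPS] and [BG]. Put $C_2=\prod_{p>2}(1-(p-1)^{-2})$. At an odd prime $p$, the local factor of $K^*(N)$ is $1-(p-1)^{-2}$ times
$$\begin{cases}1&\text{if }p\nmid N(N-1),\\[2pt] 1+\dfrac1{(p-2)(p+1)}&\text{if }p\mid N-1,\\[8pt] 1+\dfrac{p-1}{p-2}\displaystyle\sum_{j=1}^{\nu}p^{-j}&\text{if }p^\nu\|N,\ \nu\ge1.\end{cases}$$
At $2$ the local factor is $2/3$ for odd $N$, and $2-2^{1-\nu}$ if $2^\nu\|N$ with $\nu\ge1$. Hence
$$K^*(N)=C_2\sum_{d\mid N-1}f(d)\sum_{n\mid N}\frac{v(n)}n,\tag{16}$$
where $f$ and $v$ are the following multiplicative functions.

- The function $f$ is supported on squarefree integers, with $f(2)=-\frac13$ and $f(p)=\frac1{(p-2)(p+1)}$ for odd $p$.
- For odd $p$ and $j\ge1$, we have $v(p^j)=\frac{p-1}{p-2}$. Also $v(2)=0$, and $v(2^j)=2$ for $j\ge2$.

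For $N=1$ the sum over $d$ in (16) runs over all positive integers and converges absolutely.

To restrict to odd $N$, take instead $v(2)=-2$ and $v(2^j)=0$ for $j\ge2$. The right side of (16) is then unchanged for odd $N$ and vanishes for even $N$. We call these the *full case* and the *odd case*, and treat them together.

Write $v=1*b$. For odd $p$ we have $b(p)=1/(p-2)$ and $b(p^j)=0$ for $j\ge2$. At $2$ we have $b(4)=2$ and $b(2^j)=0$ for $j\ge3$. Finally, $b(2)=-1$ in the full case and $b(2)=-3$ in the odd case. It follows that
$$f(d)\ll d^{-3/2},\qquad b(c)\ll c^{-1/2},\qquad\sum_{n\le t}|v(n)|\ll t.\tag{17}$$

The conditions $n\mid N$ and $d\mid N-1$ force $(n,d)=1$. Let $\bar n$ be an inverse of $n$ modulo $d$. The number of positive $N\le x$ satisfying both conditions is
$$\Big\lfloor\frac x{dn}-\frac{\bar n}d\Big\rfloor-\Big\lfloor-\frac{\bar n}d\Big\rfloor=\frac x{dn}+\psi\Big(-\frac{\bar n}d\Big)-\psi\Big(\frac x{dn}-\frac{\bar n}d\Big).$$
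Multiply by $f(d)v(n)/n$ and sum over coprime $d\ge1$ and $n\le x$. The sum in Theorem 1 becomes $C_2(S_0+S_1-S_2)$, where $S_0,S_1,S_2$ correspond to the three terms on the right.

### The main term

By (17),
$$S_0=x\prod_p\Big(1+\frac{f(p)}p+\sum_{j\ge1}\frac{v(p^j)}{p^{2j}}\Big)+O(1).$$
For odd $p$ the factor is
$$1+\frac1{p(p-2)(p+1)}+\frac1{(p-2)(p+1)}=1+\frac1{p(p-2)}=\Big(1-\frac1{(p-1)^2}\Big)^{-1}.$$
At $2$ it is $1-\frac16+\frac16=1$ in the full case, and $1-\frac16-\frac12=\frac13$ in the odd case. So $C_2S_0$ equals $x+O(1)$ and $x/3+O(1)$ respectively.

### The secondary term

Writing $n=ck$, we have
$$S_1=\sum_{d\ge1}f(d)\sum_{\substack{c\le x\\(c,d)=1}}\frac{b(c)}c\sum_{\substack{k\le x/c\\(k,d)=1}}\frac1k\,\psi\Big(-\frac{\overline{ck}}d\Big).$$
For $d>1$, the function $k\mapsto1_{(k,d)=1}\,\psi(-\overline{ck}/d)$ is bounded, odd and $d$-periodic, so it has mean zero. By partial summation the inner sum is $O(\log2d)$. By (17), the terms with $d>1$ contribute $O(1)$.

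Since $\psi(0)=-\frac12$, the term $d=1$ gives
$$S_1=-\frac12(\log x)\sum_{c\ge1}\frac{b(c)}c+O(1).$$
The Euler factor of $\sum b(c)/c$ at an odd prime is again $1+\frac1{p(p-2)}$. At $2$ it is $1-\frac12+\frac12=1$ in the full case, and $1-\frac32+\frac12=0$ in the odd case. So $C_2S_1$ equals $-\frac12\log x+O(1)$ and $O(1)$ respectively.

### The error term

We may assume that $x$ is large. By (17),
$$S_2\ll\sum_{(c,d)=1}(cd)^{-3/2}\Bigg|\sum_{\substack{k\le x/c\\(k,d)=1}}\frac1k\,\psi\Big(\frac{x/(cd)}k-\frac{\overline{ck}}d\Big)\Bigg|.$$
The inner sum is trivially $O(\log x)$. So the terms with $\max(c,d)>(\log x)^2$ contribute $O(1)$.

For the other terms put $x'=x/(cd)$, so that $d\le(\log x')^3$. The range $x'<k\le dx'$ contributes $O(\log2d)$ to the inner sum. The range $k\le x'$ contributes $O(\mathcal E(x))$, by Proposition 6 with $\chi=1$, $a(k)=1_{(k,d)=1}$, and $\theta(k)=-\overline{ck}/d$ for $(k,d)=1$.

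Hence $S_2\ll\mathcal E(x)$. Together with the formulas for $S_0$ and $S_1$, this proves Theorem 1. ∎
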